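\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\opn}{\operatorname}
\newcommand{\Grank}{\opn{Grank}}
\newcommand{\rk}{\opn{rk}}
\newcommand{\Rk}{\opn{Rk}}
\newcommand{\Ann}{\opn{Ann}}
\newcommand{\Hom}{\opn{Hom}}
\newcommand{\Lie}{\opn{Lie}}
\newcommand{\ch}{\opn{ch}}
\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
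\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\catO}{\mathsf{O}}
\newcommand{\cell}{\mathsf{C}}

\title[Goldie Ranks and Multiplicities of Injectives]
{Goldie Ranks and Multiplicities of Injectives over Arbitrary
Enveloping Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The indecomposable injective attached to a prime ideal of an
enveloping algebra is known to occur in the minimal injective
resolution of the algebra with multiplicity equal to the Goldie
rank of the prime. We compute this number for every prime ideal,
every finite dimensional Lie algebra and every base field of
characteristic zero. The answer combines the Kazhdan-Lusztig
polynomials of a reductive group attached to the prime with the
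Schur indices of an extension of its maximal torus. It shows that
Goldie rank can drop under Mackey induction, and on passing from
a family of primitive ideals to their intersection.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $\fg$ be a finite dimensional Lie algebra over a field $\kk$
of characteristic $0$. A prime ideal $\fp \subset U(\fg)$
determines an indecomposable injective module $J(\fp)$, and one
wants to know how many times it occurs in the minimal injective
resolution of $U(\fg)$. For solvable $\fg$ this was worked out by
Barou-Malliavin \cite{BM}, Malliavin \cite{Ma} and
Brown-Levasseur \cite{BL}. Using dualizing complexes,
Yekutieli-Zhang \cite[0.3]{YZ} showed for all $\fg$ that $J(\fp)$
occurs in a single term, with multiplicity the Goldie rank
$\Grank U(\fg)/\fp$. Our aim is to compute that number.

In the solvable case it is always $1$ \cite[3.7.2]{Di}. Beyond
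this, attention has centered on primitive ideals of complex
semisimple Lie algebras. Joseph \cite{Jo} proved that their Goldie
ranks are values of polynomials, which he determined up to scalar
factors. Exact formulas were obtained in type $A$ (see \cite{Br}),
and by Losev \cite{Lo1, Lo2} for integral central characters,
apart from one orbit in type $E_8$. Premet \cite{Pr} and
Losev-Panin \cite{LP} gave upper bounds for all central
characters.

However, the injective resolution involves all primes, and the
result of \cite{YZ} holds for all $\fg$ and $\kk$. Here
a knowledge of the Goldie ranks of primitive ideals in the
semisimple case is not enough. Mackey theory, in the form given
to it by Duflo \cite{Du3}, does attach to $\fp$ a primitive ideal
of a reductive Lie algebra, but the two ideals can have different
Goldie ranks. The discrepancy depends on the fundamental group of
a stabilizer, on its component group, and on a Galois group.
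Our formula accounts for all three.

In Section 4 we associate to $\fp$, by passing to stabilizers
finitely many times, a {\em reductive datum} $(\cR, \xi)$. It
involves a field $K \supset \kk$, with algebraic closure $F$ and
Galois group $\Gamma := \opn{Gal}(F/K)$. The group $\cR$ is an
extension of $\Gamma$ by a possibly disconnected reductive group
over $F$, whose identity component we call $R$, and $\xi$ is an
$\cR$-stable primitive ideal of $U(\Lie R)$. When $\fg$ is
semisimple no reduction is needed: $K$ is the center of the ring
of fractions $Q$ of $U(\fg)/\fp$, $\cR = G(F) \rtimes \Gamma$ for
the simply connected group $G$ of $\fg$, and $\xi$ is the kernel
of $U(\fg) \otimes_{\kk} F \to Q \otimes_K F$.

Two kinds of integers are extracted from the datum. The first
kind is due to Joseph. Choose a maximal torus $T \subset R$, with
character lattice $\Lambda$, and positive roots $\Delta^+$. Let
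$h$ be the sum of the positive coroots. Write $M(\mu)$ and
$L(\mu)$ for the Verma module and the simple module of highest
weight $\mu - \rho$, and call $\mu$ dominant if
$\langle \mu, \alpha^\vee \rangle$ is not a negative integer for
any $\alpha \in \Delta^+$. Let $\lambda$ be a dominant weight
representing the central character of $\xi$, let
$\Delta_\lambda^+$ be its positive integral roots and $W_\lambda$
its integral Weyl group, with longest element $w_0$. The ideal
$\xi$ corresponds to a Kazhdan-Lusztig cell
$\cell \subset W_\lambda$, with Duflo involution $d$; the
conventions are fixed in Section 1. For $y \in \cell$ and
dominant $\mu \in \lambda + \Lambda$ put
\[ q_y(\mu) := \sum_{w \in W_\lambda} a_{y,w}\,
\langle w\mu - \mu, h \rangle^m , \qquad
a_{y,w} := (-1)^{\ell(y) + \ell(w)} P_{w_0 w, w_0 y}(1) . \]
Here $P$ denotes Kazhdan-Lusztig polynomials, and $m \geq 0$ is
the least exponent for which $q_d(\lambda) \neq 0$. The
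$q_y(\mu)$ are nonnegative integers.

The second kind is arithmetic. Let $\cN \subset \cR$ be the
stabilizer of $(T, \lambda, \Delta_\lambda^+)$. For
$\nu \in \Lambda$ define the {\em index} $\iota(\nu)$ to be the
greatest common divisor of the dimensions of the (semilinear)
$\cN$-modules whose $T$-weights lie in the finite orbit $\cN\nu$.

\begin{thm} \label{main}
Let $\fg$ be a finite dimensional Lie algebra over a field of
characteristic $0$, and let $\fp \subset U(\fg)$ be a prime ideal
with reductive datum $(\cR, \xi)$. Then
\[ \Grank U(\fg)/\fp = \frac{q_d(\lambda)}
{\gcd\, \{ \iota(y\mu - \lambda)\, q_y(\mu) \}} \, , \]
where $y$ runs over $\cell$ and $\mu$ runs over the dominant
weights in $\lambda + \Lambda$.
\end{thm}

Together with \cite[0.3]{YZ} this gives the multiplicities.

\begin{cor} \label{mult}
Let $U(\fg) \to I$ be a minimal injective resolution. The
multiplicity of $J(\fp)$ in $I^i$ is the number displayed in
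Theorem \tup{\ref{main}} if
$i = \dim \fg - \opn{GKdim} U(\fg)/\fp$, and it is $0$ for all
other $i$.
\end{cor}

\begin{cor} \label{div}
The Goldie rank of $U(\fg)/\fp$ divides that of $U(\Lie R)/\xi$.
The ideal $\fp$ is completely prime if and only if $q_d(\lambda)$
divides all the numbers $\iota(y\mu - \lambda)\, q_y(\mu)$.
\end{cor}

The quotient of the two Goldie ranks can be any positive integer
(Example \ref{exB}). For split semisimple Lie algebras the indices
are just the sizes of orbits.

\begin{cor} \label{split}
Suppose $\fg$ is split semisimple with Weyl group $W$, and take
$T$ split over $\kk$. Let $\Omega$ be the group of all $w \in W$
such that $w\lambda \in \Gamma\lambda$ and
$w\Delta_\lambda^+ = \Delta_\lambda^+$. Then Theorem
\tup{\ref{main}} holds with $\iota(\nu) = |\Omega\nu|$.
\end{cor}

If in addition $\kk$ is algebraically closed and $\fp$ is
primitive, all indices are $1$, and the formula degenerates to a
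normalization of Joseph's polynomials. For other primes the
indices matter already in rank $2$. Thus $U(\mathfrak{sp}_4)$ has
a completely prime ideal which is the intersection of a
one-parameter family of primitive ideals of Goldie rank $2$
(Example \ref{exA}).

The starting point of the proof is an induction theorem, which
plays the role that Moody's theorem \cite{Mo} plays for Goldie
ranks of group rings. We call a linear algebraic group {\em
quasi-trivial} if it is the semidirect product of its unipotent
radical with $S \times S'$, where $S$ is semisimple and simply
connected, and $S'$ is a torus whose character lattice is a
permutation Galois module.

\begin{thm} \label{induction}
Let $G$ be a quasi-trivial group over a field $K$ of
characteristic $0$, acting rationally on a noetherian $K$-algebra
$A$. Then the Grothendieck group of finitely generated
$A$-modules is generated by the classes of $G$-equivariant
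modules.
\end{thm}

We deduce this from Merkurjev's theorem for varieties \cite{Me}.
The idea of applying that theorem to Goldie ranks comes from
\cite{LP}, where it is used to express the index of an equivariant
Azumaya algebra as a greatest common divisor of dimensions of
projective representations.

Theorem \ref{induction} is established in Section 3. It turns the
Goldie rank into an equivariant invariant, and in Section 4 we
show that this invariant, unlike the Goldie rank, survives Mackey
reduction. It is evaluated in Sections 5 and 6, and the remaining
statements above are proved at the end of Section 6.

\section{Definitions and Known Results}

Noetherian means left and right noetherian. Modules over rings
are right modules, except that representations of Lie algebras
are on the left. A finitely generated module is called finite.
The ring of fractions of a semiprime noetherian ring $A$ is
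denoted by $Q(A)$.

\begin{dfn}
Let $A$ be prime noetherian. The {\em rank} of a finite
$A$-module $M$ is
\[ \rk M := \opn{length}(M \otimes_A Q(A)) / \Grank A . \]
If $A$ is only semiprime and $\fq$ is a minimal prime, we write
$\rk_{\fq} M$ for the rank of $M/M\fq$ over $A/\fq$.
\end{dfn}

Both functions are additive on short exact sequences. For prime
$A$ the ranks of all finite modules generate the group
$(\Grank A)^{-1}\ZZ$.

Let $K$ be a field of characteristic $0$, let $F$ be its
algebraic closure and $\Gamma := \opn{Gal}(F/K)$.

\begin{dfn}
Let $G_0$ be a linear algebraic group over $K$. A subgroup
$\cG \subset G_0(F) \rtimes \Gamma$ is {\em admissible} if it maps
onto $\Gamma$, it contains an open subgroup of $\Gamma$, and its
{\em algebraic part} $G := \cG \cap G_0(F)$ is Zariski closed. A
{\em $\cG$-module} is an $F$-vector space with a semilinear action
of $\cG$, such that $G$ acts rationally and each vector is fixed
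by an open subgroup of $\Gamma$. Modules over a quotient of $\cG$
are the $\cG$-modules on which the kernel acts trivially.
\end{dfn}

Every $\cG$-module is a union of finite dimensional ones. Suppose
$\cG$ acts on an affine commutative $F$-algebra $C$, making it a
$\cG$-module, and $Y \subset \opn{Spec} C$ is a $\cG$-stable
$G$-orbit. The stabilizer $\cH$ of a point $f \in Y(F)$ is then
admissible, and $\cG = G\cH$. As for algebraic groups, the fiber
at $f$ is an exact tensor equivalence from $\cG$-equivariant
quasi-coherent sheaves on $Y$ to $\cH$-modules.

\begin{dfn}
Suppose $\cG$ acts on a prime noetherian algebra $A$, making it a
$\cG$-module. The {\em rank group}
$\Rk(A, \cG) \subset \mathbb{Q}$ is the subgroup generated by the
ranks of the finite $\cG$-equivariant $A$-modules.
\end{dfn}

\begin{dfn}
A {\em Hamiltonian triple} $(\cG, A, \theta)$ consists of such an
action and a $\cG$-equivariant Lie homomorphism
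$\theta : \Lie G \to A$, satisfying:
\begin{enumerate}
\item[(i)] The image of $\theta$ generates the $F$-algebra $A$.
\item[(ii)] The derivative of the action of $G$ is
$x \mapsto [\theta(x), -]$.
\item[(iii)] The center of $Q(A)$ is $F$.
\end{enumerate}
\end{dfn}

Now let $R$ be a connected reductive group over $F$, with Lie
algebra $\fr$, and write $U := U(\fr)$. We keep the notation of
the introduction. The letter $V$ stands for finite dimensional
$R$-modules, and $V_\nu$ is the simple one with extreme weight
$\nu$. Let $\catO$ be the part of the BGG category with weights in
$\lambda - \rho + \Lambda$. Fix a regular dominant weight
$\lambda' \in \lambda + \Lambda$. Say that $y \in W_\lambda$ is
{\em compatible} with a dominant weight $\mu$ if it is the longest
element of its coset modulo the stabilizer of $\mu$. Every simple
object of $\catO$ is $L(y\mu)$ for a unique compatible pair.

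A finite $R$-equivariant $U$-module is the same as a
Harish-Chandra bimodule whose adjoint action integrates to $R$.
For dominant $\kappa \in \lambda + \Lambda$ let
$U_\kappa := U / \Ann M(\kappa)$, and for $Z \in \catO$ let
$\Phi_\kappa(Z)$ be the locally finite part of
$\Hom_F(M(\kappa), Z)$. We shall use the following classical
facts. They are in \cite{BG}, \cite{Du1, Du2} and
\cite[Chapters 4--7]{Ja}, the values of $a_{y,w}$ being given by
the Kazhdan-Lusztig theorem.

\begin{enumerate}
\item[(F1)] Finite equivariant $U_\kappa$-modules have finite
length. The functor $\Phi_\kappa$ from $\catO$ to these modules is
exact, commutes with $V \otimes -$, and sends $M(\kappa)$ to
$U_\kappa$. For regular $\kappa$ it is an equivalence, with
inverse $- \otimes_U M(\kappa)$.
\item[(F2)] $X_\nu := \Phi_\lambda(L(\lambda + \nu))$ is nonzero
exactly when $\langle \nu, \alpha^\vee \rangle \leq 0$ for all
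$\alpha \in \Delta^+$ orthogonal to $\lambda$. The nonzero $X_\nu$
are the simple equivariant $U_\lambda$-modules, without
repetition. Such an $X_\nu$ contains $V_\nu$ exactly once. It is
the constituent containing $V_\nu$ of the principal series with
parameter $(\lambda + \nu, \lambda)$, and this constituent depends
only on the Weyl group orbit of the parameter.
\item[(F3)] If $y$ is compatible with $\mu$ then
$\ch L(y\mu) = \sum_w a_{y,w} \ch M(w\mu)$, and the right
annihilator of $\Phi_{\lambda'}(L(y\mu))$ is
$\Ann L(y^{-1}\lambda')$. Otherwise the sum is $0$.
\item[(F4)] The translation functor $\Theta$ from $\lambda'$ to
$\lambda$ is exact and sends $M(\lambda')$ to $M(\lambda)$. It
sends $L(y\lambda')$ to $L(y\lambda)$ if $y$ is compatible with
$\lambda$, and to $0$ otherwise. The annihilator of $\Theta Z$
depends only on that of $Z$.
\item[(F5)] A primitive ideal $\xi$ with central character
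$\lambda$ equals $\Ann L(x\lambda)$ for some $x$ compatible with
$\lambda$. Put $\xi' := \Ann L(x\lambda')$. The module
$M(\lambda')/\xi' M(\lambda')$ has a simple socle $L(d\lambda')$,
where $d$ is an involution and $\Ann L(d\lambda') = \xi'$.
\end{enumerate}

The element $d$ in (F5) is the {\em Duflo involution} of $\xi$,
and the {\em cell} of $\xi$ is
\[ \cell := \{ y \in W_\lambda \mid
\Ann L(y^{-1}\lambda') = \xi' \} . \]

\section{Preliminary Results}

The next observation lets us recognize the rank function in
several guises.

\begin{lem} \label{unique}
Let $A$ be prime noetherian, and let $e$ be a nonnegative additive
function on finite $A$-modules with $e(A) = 1$. Then $e = \rk$.
\end{lem}

\begin{proof}
If $c$ is regular then $cA \cong A$, so $e(A/cA) = 0$. Hence $e$
vanishes on finite torsion modules. If $\rk M = a/b$ then $M^b$
contains a copy of $A^a$ with torsion quotient, and therefore
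$b\, e(M) = a$.
\end{proof}

In particular ranks are unchanged by an extension of scalars
which leaves the ring prime and noetherian.

\begin{lem} \label{filt}
Let $A$ be a prime ring with a filtration $\{A_n\}_{n \geq 0}$
such that $B := A_0$ is noetherian and
$\opn{gr} A = B[x_1, \ldots, x_v]$, with central variables of
degree $1$.
\begin{enumerate}
\item Let $\varrho$ be a nonnegative additive function on finite
$B$-modules with $\varrho(B) = 1$. Let $M$ be an $A$-module
generated by a finite $B$-submodule $M_0$. Then for $n \gg 0$ the
$v$th difference of $n \mapsto \varrho(M_0 A_n)$ equals $\rk M$.
\item If $B$ is prime then $\Grank A = \Grank B$. If moreover
$\cG$ acts on $A$ preserving the filtration, then
$\Rk(A, \cG) = \Rk(B, \cG)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\{M_n\}$ be any good filtration of $M$. The usual
induction on $v$, using the kernel and cokernel of $x_v$ on
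$\opn{gr} M$, shows that $\varrho(M_n)$ is eventually a polynomial
of degree $\leq v$. Its $v$th difference $e(M)$ is nonnegative.
It is independent of the filtration, because any two good
filtrations bound each other after a shift. Induced filtrations
show that $e$ is additive, and $e(A) = 1$. Now apply Lemma
\ref{unique}.

\medskip \noindent
(2) By (1) the rank of an $A$-module is an integral combination
of ranks of $B$-modules. These are equivariant if $M$ is, since we
may take $M_0$ to be $\cG$-stable. Conversely, (1) shows that
$\rk (Z \otimes_B A) = \rk Z$ for every finite $B$-module $Z$.
\end{proof}

\begin{lem} \label{easy}
Let an admissible group $\cH$, with algebraic part $H$, act on a
noetherian algebra $B$.
\begin{enumerate}
\item Suppose $B$ is prime and the unipotent radical $H_u$ acts
trivially on it. Then $\Rk(B, \cH) = \Rk(B, \cH/H_u)$.
\item Suppose $B$ is semiprime and $H$ is transitive on its
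minimal primes. Let $\cH'$ be the stabilizer of one of them,
$\fq$. Then $\cH'$ is admissible, and $\Rk(B/\fq, \cH')$ is
generated by the numbers $\rk_{\fq} Z$, for $Z$ a finite
$\cH$-equivariant $B$-module.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The $H_u$-invariants of a nonzero equivariant module form a
nonzero equivariant submodule. Use noetherian induction.

\medskip \noindent
(2) The group $\cH'$ maps onto $\Gamma$ by transitivity, and it
contains an open subgroup of $\Gamma$ because $\fq$ is finitely
generated. If $Z$ is $\cH$-equivariant then $Z/Z\fq$ is
$\cH'$-equivariant. Conversely, inducing an $\cH'$-equivariant
$B/\fq$-module $Z'$ up to $\cH$ gives a direct sum $Z$ of
translates of $Z'$, one for each minimal prime, and
$\rk_{\fq} Z = \rk Z'$.
\end{proof}

\section{The Induction Theorem}

Merkurjev \cite[Theorem 40]{Me} proved the following. Let $G$ be a
connected reductive group over a field $K$, such that
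$\opn{Pic} G_E = 0$ for all finite extensions $E/K$. Then for a
quasi-projective $G$-variety $Y$ the Grothendieck group of
equivariant coherent sheaves maps onto that of all coherent
sheaves. The hypothesis holds for reductive quasi-trivial groups.

The conclusion extends to every quasi-trivial group $G$ in
characteristic $0$. Indeed, if $G_r$ is a Levi factor, then
$G/G_r$ is an iterated torsor under equivariant vector bundles.
So restriction from $G$ to $G_r$ is bijective on Grothendieck
groups, by homotopy invariance \cite{Th}. When $Y$ is smooth,
coherent sheaves may be replaced by vector bundles \cite{Th}.

\begin{proof}[Proof of Theorem \textup{\ref{induction}}]
By equivariant resolution of singularities there is a smooth
projective $G$-variety $Y$ containing $G$, with its left
translation action, as an open subset.

Let $M$ be a finite $A$-module. View $M \otimes \cO(G)$ as the
regular functions $\phi : G \to M$, and define
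\[ (\phi a)(g) := \phi(g) \cdot (g^{-1} a), \qquad
(g' \phi)(g) := \phi(g'^{-1} g) . \]
This is a finite $G$-equivariant $A \otimes \cO(G)$-module. It is
free over $\cO(G)$, and its fiber at $1 \in G$ is $M$. Choose a
finite dimensional $G$-stable generating subspace. Inside the
direct image on $Y$, this subspace generates an equivariant
quasi-coherent sheaf $\cM$ of finite $A \otimes \cO_Y$-modules
which extends the given one.

Polynomial rings over $A$ are noetherian, so Serre's finiteness
theorem holds for such sheaves, with its usual proof. Hence
\[ \chi(\mathcal{E}) := \sum_i (-1)^i\,
[ \mathrm{H}^i(Y, \cM \otimes_{\cO_Y} \mathcal{E}) ] \]
defines a homomorphism from the Grothendieck group of vector
bundles on $Y$ to that of finite $A$-modules. Resolve the
structure sheaf $\cO_1$ of the point $1$ by vector bundles. As
$\cM$ is flat over $\cO_Y$ near this point, we get
$\chi(\cO_1) = [M]$. By Merkurjev's theorem $[\cO_1]$ is an
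integral combination of equivariant bundles $\mathcal{E}$. For
these, the modules $\mathrm{H}^i(Y, \cM \otimes \mathcal{E})$ are
equivariant.
\end{proof}

\section{The Reductive Datum}

The three propositions in this section construct the datum. The
reduction steps are those of Mackey theory; compare
\cite[Chapters 4 and 5]{Di} and \cite{Du3}. What has to be shown
is that they preserve rank groups.

\begin{prop} \label{start}
Let $\fp \subset U(\fg)$ be a prime ideal. There is a Hamiltonian
triple $(\cG, A, \theta)$ such that
$\Rk(A, \cG) = (\Grank U(\fg)/\fp)^{-1}\ZZ$.
\end{prop}

\begin{proof}
First we arrange that $\fg = \Lie G$ for a quasi-trivial group
$G$. If this is not so already, embed $\fg$ in $\mathfrak{gl}_n$,
and let $G_1$ be the smallest algebraic subgroup whose Lie algebra
$\fg_1$ contains $\fg$. Then $[\fg_1, \fg_1] \subset \fg$, and by
minimality $G_1$ preserves $\fg$ and $\fp$. Every torus is a
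quotient of a quasi-trivial one. So a Levi decomposition gives a
quasi-trivial group $G$ with $\hat{\fg} := \Lie G$ equal to the
product of $\fg_1$ and an abelian Lie algebra. The ring
$U(\hat{\fg})/\fp U(\hat{\fg})$ has a filtration whose graded ring
is a polynomial ring over $U(\fg)/\fp$. It is therefore prime, and
by Lemma \ref{filt}(2) it has the same Goldie rank. Replace
$(\fg, \fp)$ by $(\hat{\fg}, \fp U(\hat{\fg}))$.

Let $Q$ be the ring of fractions of $U(\fg)/\fp$, let $K$ be its
center, and let $A'$ be the image of $U(\fg) \otimes K \to Q$.
This is a prime noetherian ring with $Q(A') = Q$, and $G_K$ acts
on it rationally. By Theorem \ref{induction} the ranks of the
$G_K$-equivariant $A'$-modules generate
$(\Grank U(\fg)/\fp)^{-1}\ZZ$.

Put $A := A' \otimes_K F$ and $\cG := G(F) \rtimes \Gamma$, with
the obvious $\theta$. The ring $A$ is a quotient of
$U(\fg) \otimes F$, so it is noetherian. Its localization
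$Q \otimes_K F$ is simple with center $F$, and is a directed union
of artinian rings. Hence $A$ is prime and
$Q(A) = Q \otimes_K F$. By Galois descent, the $\cG$-equivariant
$A$-modules are the modules $M \otimes_K F$ with $M$ a
$G_K$-equivariant $A'$-module. Ranks agree by Lemma \ref{unique}.
\end{proof}

\begin{prop} \label{abelian}
Let $(\cG, A, \theta)$ be a Hamiltonian triple. Suppose $A$
contains a finite dimensional $\cG$-stable space $\fa$ of
commuting elements, with $\fa \not\subset F$. Then there is a
Hamiltonian triple with the same rank group, whose group has an
algebraic part of smaller dimension.
\end{prop}

\begin{proof}
Write $\fg := \Lie G$ and $C := F[\fa]$.

\medskip \noindent
{\em Step 1: the orbit.}
A $\fg$-stable ideal $I \subset C$ satisfies $IA = AI$. The
minimal primes of $C$ are $\fg$-stable and some product of them is
$0$. Since $A$ is prime, $C$ is a domain. Elements of $C$ act
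locally ad-nilpotently on $A$, because
$[C, \theta(\fg)] \subset C$. So multiplicative subsets of
$C \smallsetminus \{0\}$ are Ore sets, necessarily of regular
elements, and $A$ localizes to a quasi-coherent sheaf of algebras
on $\opn{Spec} C$.

A $G^\circ$-invariant rational function on $\opn{Spec} C$ is
central in $Q(A)$, hence constant. By Rosenlicht's theorem
$G^\circ$ has a dense open orbit $Y$. It is $\cG$-stable, and
$v := \dim Y > 0$ since $C \neq F$. Choose $f \in Y(F)$. Let
$\cH$ be its stabilizer, with algebraic part $H$ and Lie algebra
$\fh$. Thus $\dim H < \dim G$. Let $\cA$ be the sheaf on $Y$
defined by $A$.

\medskip \noindent
{\em Step 2: the filtration.}
Let $\fh_Y$ be the kernel of the surjection
$\cO_Y \otimes \fg \to \mathcal{T}_Y$ onto the tangent sheaf.
Extend $\theta$ to a left $\cO_Y$-linear map
$\cO_Y \otimes \fg \to \cA$. Let $\cB \subset \cA$ be the subsheaf
of algebras generated by $\cO_Y$ and $\theta(\fh_Y)$. It is
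$\cG$-equivariant, and $\cO_Y$ is central in it.

Locally choose \'etale coordinates $y_1, \ldots, y_v$. Lift the
$\partial / \partial y_i$ to $\cO_Y \otimes \fg$, and let
$D_i \in \cA$ be the images. Then $[D_i, \cB] \subset \cB$ and
$[D_i, D_j] \in \cB$, so the ordered monomials in the $D_i$ span
$\cA$ over $\cB$ on either side. They are independent, as one sees
by taking commutators with the $y_j$ and using
$[D_i, y_j] = \delta_{ij}$. The monomials of degree $\leq n$ span
the sheaf $\cA_n$ of sections killed by any $n + 1$ commutators
with functions. This is a $\cG$-stable filtration, and locally
$\opn{gr} \cA = \cB[x_1, \ldots, x_v]$.

\medskip \noindent
{\em Step 3: the new triple.}
Let $B$ be the fiber of $\cB$ at $f$. The map $\fh_Y \to \cB$
induces an $\cH$-equivariant Lie homomorphism
$\theta' : \fh \to B$ whose image generates $B$. In particular $B$
is noetherian. An element $x \in \fh$ can be written near $f$ as
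$\tilde{x} + \sum c_i \otimes x_i$, with $\tilde{x}$ a section of
$\fh_Y$ and $c_i(f) = 0$. For $b \in \cB$ we have
\[ [\theta(x), b] = [\theta(\tilde{x}), b] +
\sum c_i\, [\theta(x_i), b] . \]
So the derivative of the action of $H$ on $B$ is given by
$\theta'$.

An $H$-stable ideal $I \subset B$ corresponds to a $G$-stable
ideal $\cI \subset \cB$, and $\cI\cA = \cA\cI$. Because the
localizations of $A$ are prime, a product of nonzero $H$-stable
ideals of $B$ is nonzero. Hence $B$ is semiprime and $H$ permutes
its minimal primes transitively. Fix one of them, $\fq$, with
stabilizer $\cH' \subset \cH$.

We check that $Q(B/\fq)$ has center $F$. For $z$ central in $Q(B)$
let $I := \{ b \in B \mid zb \in B \}$. Multiplication by $z$ is a
map $I \to B$ commuting with $\fh$, hence with $H^\circ$. So $H$
acts on the center of $Q(B)$ through a finite group. If $z$ is
$H$-invariant, this map induces a $G$-equivariant right
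$\cA$-linear map $\cI\cA = \cI \otimes_{\cB} \cA \to \cA$. It
commutes with $[\theta(\fg), -]$, so it is left linear too. At the
generic point it is thus multiplication by a central element of
$Q(A)$, and $z \in F$. It follows that the center of $Q(B)$ is
integral over $F$, so it is a product of copies of $F$. We have
shown that $(\cH', B/\fq, \theta')$ is a Hamiltonian triple.

\medskip \noindent
{\em Step 4: ranks.}
Let $\eta$ be the generic point of $Y$, and let $F'$ be the
function field of $G^\circ$. The orbit map $G^\circ \to Y$
trivializes equivariant sheaves. In particular
$\cB_\eta \otimes_{F(Y)} F' \cong B \otimes_F F'$. This ring is
semiprime noetherian, and $\fq \otimes F'$ is a minimal prime of
it, since $F$ is algebraically closed. For a finite
$\cB_\eta$-module $Z$ put
\[ \varrho(Z) := \rk_{\fq \otimes F'}(Z \otimes_{F(Y)} F') . \]
If $\mathcal{Z}$ is an equivariant $\cB$-module with finite fiber
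$\mathcal{Z}(f)$, then
$\varrho(\mathcal{Z}_\eta) = \rk_{\fq} \mathcal{Z}(f)$. Lemma
\ref{filt}(1) applies to $\cB_\eta \subset \cA_\eta$ and
$\varrho$, and $Q(\cA_\eta) = Q(A)$.

Let $M$ be a finite equivariant $A$-module, generated by a finite
dimensional $\cG$-stable subspace $M_0$. The sheaves
$M_0\cA_n \subset M \otimes_A \cA$ are equivariant $\cB$-modules
with finite fibers. By Lemmas \ref{filt}(1) and \ref{easy}(2) we
get $\rk M \in \Rk(B/\fq, \cH')$.

Conversely, let $Z$ be a finite $\cH$-equivariant $B$-module and
$\mathcal{Z}$ the corresponding sheaf. Since $Y$ is quasi-affine,
$\mathcal{Z} \otimes_{\cB} \cA$ is generated by its global
sections. These contain a finite equivariant $A$-module $M$ with
$M \otimes_A \cA_\eta = \mathcal{Z}_\eta \otimes_{\cB_\eta}
\cA_\eta$. Lemma \ref{filt}(1) gives
$\rk M = \varrho(\mathcal{Z}_\eta) = \rk_{\fq} Z$. Therefore
$\Rk(A, \cG) = \Rk(B/\fq, \cH')$.
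\end{proof}

Given a Hamiltonian triple, let $G_u$ be the unipotent radical of
$G$, and consider the nilpotent Lie algebra
$\fn := \theta(\Lie G_u) + F \subset A$.

\begin{prop} \label{heis}
Suppose every $\cG$-stable abelian ideal of $\fn$ lies in $F$. Put
$\cR := \cG/G_u$ and $R := G^\circ/G_u$. Then there is an
$\cR$-stable primitive ideal $\xi \subset U(\fr)$ such that
$\Rk(A, \cG) = \Rk(U(\fr)/\xi, \cR)$.
\end{prop}

\begin{proof}
The center of $\fn$ is $F$. If $\fn$ had nilpotency class at
least $3$, the next to last nonzero term of its lower central
series would be abelian and not central. So $\fn$ is a Heisenberg
algebra (possibly equal to $F$), and it generates a Weyl algebra
$D \subset A$. As $\fn$ acts locally ad-nilpotently, we have
$A = D \otimes B$, where $B$ is the centralizer of $D$
\cite[Section 4.6]{Di}. The ring $B$ is prime and $\cG$-stable,
and $G_u$ acts trivially on it.

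Identify $R$ with a Levi factor of $G^\circ$. The sum $\fn_1$ of
the nontrivial simple $R$-submodules of $\fn$ is a symplectic
space commuting with $\fn^R$. For $x \in \fr$ let
$\theta_D(x) \in D$ be the symmetrized quadratic expression in
$\fn_1$ which acts on $\fn$ as $x$ does. Then
$\theta_B := \theta - \theta_D$ is a Lie homomorphism
$\fr \to B$. Its image generates $B$, because $D$ and
$\theta(\fr)$ generate $A$. It is equivariant for the normalizer
of $R$ in $\cG$. This normalizer maps onto $\cR$, since Levi
factors are conjugate under $G_u$.

Thus $B \cong U(\fr)/\xi$, equivariantly for $\cR$. The center of
$Q(B)$ is central in $Q(A)$, so the prime $\xi$ has a central
character and is primitive \cite[Section 8.5]{Di}. Filter $A$ by
the degree in $\fn$, and apply Lemmas \ref{filt}(2) and
\ref{easy}(1).
\end{proof}

\begin{dfn}
Start with the triple built from $\fp$ in Proposition
\ref{start}. As long as $\fn$ has a $\cG$-stable abelian ideal
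$\fa \not\subset F$, pass to the triple built in Proposition
\ref{abelian}. This stops after at most $\dim G$ steps. The pair
$(\cR, \xi)$ then produced by Proposition \ref{heis} is called a
{\em reductive datum} of $\fp$.
\end{dfn}

Whatever choices are made along the way, we have
\begin{equation} \label{reduction}
(\Grank U(\fg)/\fp)^{-1}\ZZ = \Rk(U(\fr)/\xi, \cR) .
\end{equation}

\section{Goldie Rank, Part I}

In this section only the connected group $R$ acts, and
``equivariant'' refers to it. We find the ranks of the simple
equivariant modules over a primitive quotient $B$ of
$U = U(\fr)$.

\begin{lem} \label{faithful}
A finite equivariant $B$-module $X$ has positive rank if and only
if it is faithful. In that case every finite equivariant
$B$-module is a subquotient of $V \otimes X$ for some $V$.
\end{lem}

\begin{proof}
Let $V_0 \subset X$ be an $R$-stable finite dimensional generating
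subspace. Its annihilator is an $R$-stable right ideal. So it is
two-sided, and equals $\Ann X$. If $\rk X = 0$ it contains a
regular element. If $\Ann X \neq 0$ then $\rk X = 0$, because a
nonzero ideal contains a regular element. Finally, if $X$ is
faithful then $B$ embeds in $V_0^* \otimes X$, and every finite
equivariant module is a quotient of some $V \otimes B$.
\end{proof}

Grade $Z \in \catO$ by giving the weight
$\lambda - \rho + \nu$ the degree $-\langle \nu, h \rangle$. The
Hilbert series $H_Z(t)$ is a Laurent polynomial divided by
$\prod_{\alpha \in \Delta^+} (1 - t^{\langle \alpha, h \rangle})$.
If its pole at $t = 1$ has order at most $s$, put
\[ e_s(Z) := \lim_{t \to 1}\, (1 - t)^s H_Z(t) . \]
This function is additive. The part $Z^{\leq n}$ of degree at most
$n$ has dimension $e_s(Z)\, n^s/s! + o(n^s)$, so $e_s \geq 0$.

The next lemma is proved by moving a module into general position,
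in the spirit of Kleiman's transversality theorem.

\begin{lem} \label{transv}
Let $0 \neq Z \in \catO$ be a left $B$-module all of whose nonzero
submodules are faithful, and let $s$ be the order of the pole of
$H_Z$ at $1$. Then for every finite equivariant $B$-module $X$
\[ e_s(X \otimes_B Z) = \rk X \cdot e_s(Z) . \]
\end{lem}

\begin{proof}
Let $B$ act on the regular functions $\phi : R \to Z$ by
$(b\phi)(g) := (gb)\phi(g)$. The $B$-torsion submodule is stable
under $\cO(R)$ and under right translations, so it has the form
$Z_0 \otimes \cO(R)$ for a subspace $Z_0 \subset Z$. The
annihilator of a constant function $z \neq 0$ is an $R$-stable
left ideal of $B$. It is thus two-sided and kills $Bz$, so it is
$0$. Hence $Z_0 = 0$. Consequently, if $F'$ is the function field
of $R$ and $g \in R(F')$ is the generic point, then
$Z' := Z \otimes F'$, with $b$ acting as $gb$, is a torsion-free
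$B$-module.

For a matrix $\varphi$ over $B$ with $a$ columns, let
$r_n(\varphi)$ be the rank over $F'$ of its restriction to
$(Z^{\leq n} \otimes F')^a \subset (Z')^a$. A square matrix which
is invertible over $Q(B)$ acts injectively on powers of $Z'$, and
it shifts degrees by a bounded amount. So multiplying $\varphi$ on
either side by such a matrix changes $r_n(\varphi)$ by $o(n^s)$.

Choose an equivariant presentation
\[ V_1 \otimes B \xrightarrow{\ \varphi\ } V_0 \otimes B
\to X \to 0 , \]
and let $r := \Grank B$. Over $Q(B)$ the kernel, image and
cokernel of $\varphi^{\oplus r}$ are free. So this matrix is
equivalent to a diagonal one with $r(\dim V_0 - \rk X)$ entries
$1$ and the others $0$. Clearing denominators we obtain
\[ r_n(\varphi) = (\dim V_0 - \rk X) \dim Z^{\leq n} + o(n^s) . \]
On the other hand $\varphi$ is equivariant, so $g\varphi$ differs
from $\varphi$ by invertible matrices over $F'$. Hence
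$r_n(\varphi)$ is also the rank on $V_1 \otimes Z^{\leq n}$ of the
untwisted map $V_1 \otimes Z \to V_0 \otimes Z$. That map is a
morphism in $\catO$ with cokernel $X \otimes_B Z$. Comparing
leading terms gives the assertion.
\end{proof}

From now on $B = U/\xi$. Write $\Phi := \Phi_\lambda$ and
$L_0 := L(d\lambda)$. Let $s$ be the order of the pole of
$H_{L_0}$, and $e := e_s$. Denote by $\mathsf{S}$ the set of
modules $L(y\mu)$ with $y \in \cell$ compatible with the dominant
weight $\mu \in \lambda + \Lambda$. Since $B$ is prime and has
finite length as a bimodule, it has a smallest nonzero ideal
$I_0$, and $\rk I_0 = 1$.

\begin{lem} \label{cells}
\begin{enumerate}
\item $L_0 \in \mathsf{S}$, $\Ann L_0 = \xi$ and
$\Phi(L_0) \cong I_0$.
\item A simple module $L \in \catO$ lies in $\mathsf{S}$ if and
only if it is a subquotient of some $V \otimes L_0$ and
$e(L) > 0$. In that case $L_0$ is a subquotient of some
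$V \otimes L$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $M' := M(\lambda')/\xi' M(\lambda')$.

\medskip \noindent
(1) The modules $M'$, $L(d\lambda')$ and $L(x\lambda')$ in (F5)
all have annihilator $\xi'$. By (F4) their translates all have
annihilator $\xi$. In particular $d$ is compatible with $\lambda$,
and $L_0 = \Theta L(d\lambda')$. As $d \in \cell$, the first two
claims follow.

If $\alpha \in \Delta^+$ is orthogonal to $\lambda$ then
$d^{-1}\alpha = d\alpha$ is negative, so
$\langle d\lambda, \alpha^\vee \rangle \leq 0$. By (F2) the
bimodule $\Phi(L_0)$ is simple, and its left annihilator is
$\Ann L_0 = \xi$. It embeds in $\Phi(\Theta M')$. The latter is a
quotient of $U_\lambda$ killed by $\xi$, hence a quotient of $B$.
All composition factors of $B$ other than $I_0$ are killed by
$I_0$. Therefore $\Phi(L_0) \cong I_0$.

\medskip \noindent
(2) Let $\Psi := \Phi_{\lambda'}$ and $B' := U/\xi'$, and let $s'$
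be the order of the pole of $H_{M'}$. If $\Psi(L)$ is a
$B'$-module then $L \cong \Psi(L) \otimes_{B'} M'$ by (F1). By
(F5) we may apply Lemma \ref{transv} to $M'$, and it gives
$e_{s'}(L) = \rk \Psi(L) \cdot e_{s'}(M')$. According to (F3),
$L \in \mathsf{S}$ precisely when $\Psi(L)$ is a faithful
$B'$-module. Taking $L = L_0$ shows that $s' = s$. Everything now
follows from Lemma \ref{faithful}, because $\Psi$ is an
equivalence commuting with $V \otimes -$.
\end{proof}

\begin{prop} \label{ranks}
The simple equivariant $B$-modules of positive rank are the
$X_{y\mu - \lambda}$ with $L(y\mu) \in \mathsf{S}$, and
\[ \rk X_{y\mu - \lambda} = q_y(\mu) / q_d(\lambda) . \]
If $y \in \cell$ is not compatible with $\mu$ then
$q_y(\mu) = 0$.
\end{prop}

\begin{proof}
Let $L \in \mathsf{S}$. By Lemma \ref{cells}, $\Phi(L)$ is a
subquotient of some $V \otimes I_0$, so it is a $B$-module. Also
$I_0$ is a subquotient of some $V \otimes \Phi(L)$, so
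$\rk \Phi(L) > 0$.

Conversely, let $X = \Phi(L)$ be a simple equivariant $B$-module
of positive rank, with $L$ simple. Applying (F1) to an equivariant
presentation of $X$ we get
$\Phi(X \otimes_B L_0) \cong X \otimes_B I_0$. This module maps
onto $X$ with a kernel of rank $0$. Hence $L$ occurs once in
$X \otimes_B L_0$, and $\Phi$ sends the other composition factors
to modules of rank $0$. By the first paragraph those factors are
not in $\mathsf{S}$. They are subquotients of some
$V \otimes L_0$, so $e$ vanishes on them. Lemma \ref{transv} now
yields
\[ e(L) = e(X \otimes_B L_0) = \rk X \cdot e(L_0) > 0 . \]
Thus $L \in \mathsf{S}$ and $\rk X = e(L)/e(L_0)$.

It remains to compute $e$. By (F3) the numerator of
$H_{L(y\mu)}(t)$ is a power of $t$ times
$\sum_w a_{y,w}\, t^{-\langle w\mu - \mu, h \rangle}$. Substitute
$t = \exp(-z)$ and expand in $z$. For $L_0$ this shows that
$m = |\Delta^+| - s$. For any $L(y\mu) \in \mathsf{S}$ it then
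gives
\[ q_y(\mu) = e(L(y\mu)) \cdot m!
\prod_{\alpha \in \Delta^+} \langle \alpha, h \rangle . \]
The last assertion of the proposition also follows from (F3).
\end{proof}

\section{Goldie Rank, Part II}

We now bring in the whole group $\cR$. It permutes the
isomorphism classes of $R$-equivariant $B$-modules by transport of
structure, and preserves their ranks. Recall that $\cN$ is the
stabilizer of $(T, \lambda, \Delta_\lambda^+)$.

\begin{lem} \label{normalizer}
One has $\cR = R\cN$ and $R \cap \cN = T$. An element $n \in \cN$
carries $X_\nu$ to $X_{n\nu}$.
\end{lem}

\begin{proof}
After multiplication by an element of $R$, a given element of
$\cR$ normalizes $T$. It preserves the central character of $\xi$,
so after a further correction by the Weyl group it fixes
$\lambda$. It then permutes the positive systems of integral roots
for which $\lambda$ is dominant. The stabilizer of $\lambda$ in
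the Weyl group is simply transitive on these systems. This proves
the first sentence.

The condition on $\nu$ in (F2) is invariant under $\cN$. Transport
by $n$ sends $X_\nu$ to the constituent with parameter
$(\lambda + n\nu, \lambda)$, formed with respect to another Borel
subgroup containing $T$. An inner automorphism restores the Borel
subgroup and moves the parameter by an element of the Weyl group.
By (F2) the result is $X_{n\nu}$.
\end{proof}

Since $T$ and $\lambda$ are defined over a finite extension of
$K$, the lemma shows that the preimage of $\cN$ in $\cG$ is
admissible. So $\cN$-modules, and the indices $\iota(\nu)$, are
defined.

\begin{prop} \label{clifford}
The group $\Rk(B, \cR)$ is generated by the numbers
$\iota(\nu) \rk X_\nu$, where $X_\nu$ runs over the simple
$R$-equivariant $B$-modules.
\end{prop}

\begin{proof}
By (F2), the weight space of weight $\nu$ in the copy of $V_\nu$
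inside $X_\nu$ is a line $\ell_\nu$. In particular the
endomorphisms of $X_\nu$ are scalars.

The rank group is generated by the ranks of the simple
$\cR$-equivariant modules. Let $X$ be one of them. Its socle as an
$R$-equivariant module is $\cR$-stable, so $X$ is semisimple. By
Lemma \ref{normalizer} it is a direct sum of modules $X_{\nu'}$
with $\nu'$ in a single orbit $\cN\nu$. The sum $E$ of the lines
$\ell_{\nu'}$ in the summands does not depend on the
decomposition. Hence it is an $\cN$-module with weights in
$\cN\nu$. So $\rk X = \dim E \cdot \rk X_\nu$ is a multiple of
$\iota(\nu) \rk X_\nu$.

Conversely, let $E$ be a finite dimensional $\cN$-module with
weights in $\cN\nu$. We construct an $\cR$-equivariant module of
rank $\dim E \cdot \rk X_\nu$. Let $\cN_\nu$ be the stabilizer of
$\nu$, which acts on the weight space $E_\nu$, and let
$\cR_\nu := R\cN_\nu$. Consider the group $\tilde{\cR}$ of pairs
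$(g, \tau)$, where $g \in \cR_\nu$ and $\tau$ is a $g$-semilinear
bijection of $X_\nu$ satisfying
\[ \tau(xb) = \tau(x)\, g(b), \qquad
\tau(rx) = (grg^{-1})\, \tau(x) \]
for $b \in B$ and $r \in R$. By Lemma \ref{normalizer} it is an
extension of $\cR_\nu$ by $F^\times$. It contains $R$ as a normal
subgroup. The preimage $\tilde{\cN}$ of $\cN_\nu$ preserves
$\ell_\nu$. As $T$ acts on both $\ell_\nu$ and $E_\nu$ by $\nu$,
the space $\Hom_F(\ell_\nu, E_\nu)$ is a semilinear representation
of $\tilde{\cN}/T = \tilde{\cR}/R$.

On $X_\nu \otimes_F \Hom_F(\ell_\nu, E_\nu)$ the subgroup
$F^\times$ acts trivially, so $\cR_\nu$ acts. The pair
$(X_\nu, \ell_\nu)$ is defined over a finite extension of $K$;
hence each vector is fixed by an open subgroup of $\Gamma$. We
have obtained an $\cR_\nu$-equivariant $B$-module of rank
$\dim E_\nu \cdot \rk X_\nu$. Inducing it to $\cR$ multiplies the
rank by $[\cR : \cR_\nu] = |\cN\nu| = \dim E / \dim E_\nu$.
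\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{main}}]
By (\ref{reduction}) and Propositions \ref{ranks} and
\ref{clifford}, the group $(\Grank U(\fg)/\fp)^{-1}\ZZ$ is
generated by the numbers
$\iota(y\mu - \lambda)\, q_y(\mu)/q_d(\lambda)$.
\end{proof}

\begin{proof}[Proof of Corollaries \textup{\ref{mult}} and
\textup{\ref{div}}]
By \cite[0.3]{YZ} the multiplicity is $\Grank U(\fg)/\fp$ in the
indicated degree and $0$ elsewhere. The divisibility statement
follows from (\ref{reduction}), since
$\Rk(B, \cR) \subset (\Grank B)^{-1}\ZZ$. A prime is completely
prime exactly when its Goldie rank is $1$.
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{split}}]
Here $\cR = G(F) \rtimes \Gamma$ and $\Gamma$ acts trivially on
$\Lambda$. So $\cN$ acts on $\Lambda$ through $\Omega$, and
$|\Omega\nu|$ divides $\iota(\nu)$. The representation $V_\nu$ is
defined over $\kk$, so it is an $\cR$-module. Its weight spaces
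with weights in $\Omega\nu$ are lines, and their sum is an
$\cN$-module of dimension $|\Omega\nu|$.
\end{proof}

\section{Examples}

In all the examples $\lambda$ is regular and
$\xi = \Ann L(\lambda)$. Then $\cell = \{1\}$, and $q_1(\mu)$ is a
constant multiple of
$\prod_{\alpha \in \Delta_\lambda^+}
\langle \mu, \alpha^\vee \rangle$. Each example isolates one way
in which the Goldie rank of $\fp$ can differ from that of $\xi$.
The first comes from Galois orbits.

\begin{exa} \label{exA}
Let $\fg := \mathfrak{sp}_4(\mathbb{C})$, with
$\Lambda = \ZZ^2$ and coroots $\pm e_1 \pm e_2$, $\pm e_i$. Fix an
integer $c \geq 1$, and put
$\lambda_t := \frac{1}{2}(t + c, t - c)$. For $t \notin \ZZ$ the
only positive integral root is $e_1 - e_2$, so $q_1(\mu)$ is
proportional to $\mu_1 - \mu_2$. Hence for
$t \in \mathbb{C} \smallsetminus \ZZ$ the primitive ideal
$\Ann L(\lambda_t)$ has Goldie rank $c$.

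These $L(\lambda_t)$ are fibers of one generalized Verma module
over $\mathbb{C}[t]$. So the intersection $\fp$ of their
annihilators is the annihilator in $U(\fg)$ of $L(\lambda_t)$ for
an indeterminate $t$. The values of the central character generate
the field $K = \mathbb{C}(t^2)$. The ideal
$\xi = \Ann L(\lambda_t)$ is defined over $K$, being the only
maximal ideal with that central character. It follows that $\fp$
is prime, and that $K$ is the center of its ring of fractions.

The substitution $t \mapsto -t$ acts on $\lambda_t$ as the
reflection $(\nu_1, \nu_2) \mapsto (-\nu_2, -\nu_1)$, which fixes
$e_1 - e_2$. So $\Omega$ has order $2$. A fixed weight $\nu$
contributes $c + 2\nu_1$ to the greatest common divisor, and any
other weight contributes $2(c + \nu_1 - \nu_2)$. Therefore
\[ \Grank U(\fg)/\fp =
\begin{cases}
c & \text{if $c$ is odd}, \\
c/2 & \text{if $c$ is even}.
\end{cases} \]
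For $c = 2$ the ideal $\fp$ is completely prime.
\end{exa}

For the next two examples let $\kk = \mathbb{C}$ and
$\fg := \mathfrak{sl}_N \ltimes \fa$, where $\fa$ is a
representation of $\mathrm{SL}_N$. Suppose $0 \neq f \in \fa^*$
has a reductive stabilizer $R_f \subset \mathrm{SL}_N$, with Lie
algebra $\fr$. Let $Z$ be a simple $\fr$-module whose annihilator
$\xi$ is $R_f$-stable. The $\fg$-module induced from the
$\fr \ltimes \fa$-module $Z \otimes f$ is simple
\cite[Section 5.3]{Di}. Let $\fp$ be its annihilator.

Then $(R_f, \xi)$ is a reductive datum of $\fp$. Indeed, the orbit
$Y$ in Proposition \ref{abelian} is that of $f$, and the fiber $B$
is a quotient of $U(\fr)$ acting on $Z$. The kernel of this action
is an $R_f$-stable ideal. It generates an ideal of $\cA$ which
kills the induced module, so it is $0$.

\begin{exa} \label{exB}
Take $N = n^2$ with $n \geq 2$, and let $f$ be the multiplication
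tensor of the matrix algebra $\mathrm{M}_n(\mathbb{C})$. Then
$R_f = \mathrm{PGL}_n$. Let $Z := \mathbb{C}^n$, so that $\xi$ has
Goldie rank $n$. Here $\cN = T$, and $\Lambda$ is the root
lattice. Up to a common factor, the nonzero numbers $q_1(\mu)$ are
the dimensions of the simple $\mathrm{SL}_n$-modules on which the
center acts as it does on $Z$. Each such dimension is divisible by
$n$, because central elements act with determinant $1$. Hence the
induced primitive ideal $\fp$ is completely prime.
\end{exa}

The component group can have the same effect, even when it acts
trivially on $R$.

\begin{exa} \label{exC}
Every proper reductive subgroup of $\mathrm{SL}_N$ is of the form
$R_f$, since the quotient by it is affine. Let $Z$ be the two
dimensional simple $\mathfrak{sl}_2$-module, so that $\lambda = 2$
and $\Lambda = \ZZ$. If $R_f = \mathrm{SL}_2$ then $\fp$ has
Goldie rank $2$.

Now let $R_f := (\mathrm{SL}_2 \times Q_8)/\{\pm 1\}$, the central
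product with the quaternion group. The pair $(R, \xi)$ is
unchanged, and $\cN = T Q_8$ acts trivially on $\Lambda$. But on a
module of odd weight $\nu$ the center of $Q_8$ acts by $-1$, so
$\iota(\nu) = 2$. For even $\nu$ the index is $1$. The greatest
common divisor of the numbers $\iota(\nu)(2 + \nu)$ is $2$, and
$\fp$ is completely prime.
\end{exa}

Finally, over a field which is not algebraically closed the
indices detect the division algebras of Tits \cite{Ti}. The
smallest case provides a check on the formula.

\begin{exa}
Let $\kk = \mathbb{R}$ and $\fg := \mathfrak{su}_2$, and let $\fp$
be the annihilator of the simple complex representation of
dimension $c$. Then $K = \mathbb{R}$ and $\lambda = c$. The group
$\cN$ is generated by $T$ and an antilinear element whose square
is $-1 \in T$. So $\iota(\nu)$ is $2$ for odd $\nu$ and $1$ for
even $\nu$. Theorem \ref{main} gives Goldie rank $c$ for odd $c$
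and $c/2$ for even $c$. This agrees with the classical
identification of $U(\fg)/\fp$ with $\mathrm{M}_c(\mathbb{R})$ and
$\mathrm{M}_{c/2}(\mathbb{H})$ respectively.
\end{exa}

\begin{thebibliography}{Du3}

\bibitem[BM]{BM} G. Barou and M.-P. Malliavin, Sur la r\'esolution
injective minimale de l'alg\`ebre enveloppante d'une alg\`ebre de
Lie r\'esoluble, J. Pure Appl. Algebra \textbf{37} (1985).

\bibitem[BG]{BG} J. N. Bernstein and S. I. Gelfand, Tensor
products of finite and infinite dimensional representations of
semisimple Lie algebras, Compositio Math. \textbf{41} (1980),
245--285.

\bibitem[BL]{BL} K. A. Brown and T. Levasseur, Cohomology of
bimodules over enveloping algebras, Math. Z. \textbf{189} (1985).

\bibitem[Br]{Br} J. Brundan, M{\oe}glin's theorem and Goldie rank
polynomials in Cartan type A, Compositio Math. \textbf{147}
(2011).

\bibitem[Di]{Di} J. Dixmier, ``Enveloping Algebras,'' Graduate
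Studies in Math. \textbf{11}, Amer. Math. Soc., 1996.

\bibitem[Du1]{Du1} M. Duflo, Repr\'esentations irr\'eductibles des
groupes semi-simples complexes, in: Lecture Notes in Math.
\textbf{497}, Springer, 1975.

\bibitem[Du2]{Du2} M. Duflo, Sur la classification des id\'eaux
primitifs dans l'alg\`ebre enveloppante d'une alg\`ebre de Lie
semi-simple, Ann. of Math. \textbf{105} (1977).

\bibitem[Du3]{Du3} M. Duflo, Th\'eorie de Mackey pour les groupes
de Lie alg\'ebriques, Acta Math. \textbf{149} (1982).

\bibitem[Ja]{Ja} J. C. Jantzen, ``Einh\"ullende Algebren
halbeinfacher Lie-Algebren,'' Springer, 1983.

\bibitem[Jo]{Jo} A. Joseph, Goldie rank in the enveloping algebra
of a semisimple Lie algebra I, II, J. Algebra \textbf{65} (1980).

\bibitem[Lo1]{Lo1} I. Losev, Dimensions of irreducible modules
over W-algebras and Goldie ranks, Invent. Math. \textbf{200}
(2015), 849--923.

\bibitem[Lo2]{Lo2} I. Losev, Quantizations of regular functions on
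nilpotent orbits, Bull. Inst. Math. Acad. Sin. (N.S.) \textbf{13}
(2018).

\bibitem[LP]{LP} I. Losev and I. Panin, Goldie ranks of primitive
ideals and indexes of equivariant Azumaya algebras,
arXiv:1802.05651.

\bibitem[Ma]{Ma} M.-P. Malliavin, Modules sans torsion et modules
injectifs sur les alg\`ebres de Lie r\'esolubles, J. Algebra
\textbf{83} (1983).

\bibitem[Me]{Me} A. S. Merkurjev, Equivariant K-theory, in:
``Handbook of K-Theory,'' Springer, 2005.

\bibitem[Mo]{Mo} J. A. Moody, Brauer induction for $G_0$ of
certain infinite groups, J. Algebra \textbf{122} (1989).

\bibitem[Pr]{Pr} A. Premet, Enveloping algebras of Slodowy slices
and Goldie rank, Transform. Groups \textbf{16} (2011).

\bibitem[Th]{Th} R. W. Thomason, Algebraic K-theory of group
scheme actions, in: Ann. of Math. Studies \textbf{113}, Princeton
Univ. Press, 1987.

\bibitem[Ti]{Ti} J. Tits, Repr\'esentations lin\'eaires
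irr\'eductibles d'un groupe r\'eductif sur un corps quelconque,
J. Reine Angew. Math. \textbf{247} (1971).

\bibitem[YZ]{YZ} A. Yekutieli and J. J. Zhang, Multiplicities of
indecomposable injectives, J. London Math. Soc. \textbf{71}
(2005).

\end{thebibliography}

\end{document}
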